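\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\barO}{\overline{O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\reg}{\mathrm{reg}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Killing tensors and boundary values]{Killing tensors on
symmetric spaces\\ and their boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a simply connected Riemannian symmetric space. A Killing
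tensor on $M$ is called hidden if it is not a polynomial in Killing
vector fields. We determine, for all ranks at once, which symmetric
spaces carry hidden Killing tensors.

We prove that Killing tensors on a space of non--compact type extend to
the boundary at infinity and can be recovered from there. They form a
free module over the parallel symmetric tensors, and modulo these they
are the holomorphic symmetric tensor fields on the complexified
Furstenberg boundary. This gives their dimension in every rank.

We deduce that hidden Killing tensors exist exactly when, up to duality,
$M$ has a factor $Sp(p+q)/Sp(p)Sp(q)$ with $p\geq q+2$, $F_4/Spin(9)$,
$E_6/F_4$, $E_6/Spin(10)U(1)$, $E_7/E_6U(1)$ or $E_8/E_7Sp(1)$. On these
spaces the least rank of a hidden Killing tensor is $2q$, $2$, $2$, $3$,
$3$ and $5$, respectively.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
Consider a Riemannian manifold $M$. A Killing tensor of rank $d$ on $M$
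is a first integral of the geodesic flow which is a homogeneous
polynomial of degree $d$ in the velocity. Polynomials in Killing vector
fields are obvious examples, and these are called \emph{decomposable}.
The remaining ones, which we call \emph{hidden}, are responsible for
many of the classical cases of integrability, starting with Jacobi's
work on the ellipsoid. In constant curvature there are no hidden Killing
tensors, see \cite{Ta,Th}. The problem list \cite[\S 3.1.2]{BMMT} asks
whether the same holds for symmetric spaces.

It does for complex projective space, see \cite{E}. However, Matveev and
Nikolayevsky \cite{MN1} found hidden Killing tensors of rank two on
$\mathbb HP^n$ for $n\geq 3$ and on the Cayley plane, so the problem
became to decide which symmetric spaces have hidden Killing tensors.
This has been approached one family at a time, and mostly for quadratic
tensors, see \cite{MN2}. Eastwood and Leistner \cite{EL} found hidden
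quadratic Killing tensors on $E_6/F_4$ and showed that there are none on
$SU(6)/Sp(3)$. There are also none on the classical compact groups
\cite{MNN} and on some further spaces of higher rank \cite{NN}. For
tensors of arbitrary rank, Dearricott and Nikolayevsky \cite{DN} have
determined generators on $\mathbb HP^n$.

In this article we solve the problem for all symmetric spaces and all
ranks. The answer is Theorem \ref{main}: a simply connected Riemannian
symmetric space has hidden Killing tensors if and only if one of its
irreducible factors, or the dual of that factor, occurs in the following
table.
\begin{equation}\label{table}
\begin{array}{l|l|c}
\text{type} & \text{compact form} & \text{least hidden rank}\\ \hline
\mathrm{CII} & Sp(p+q)/Sp(p)Sp(q),\quad p\geq q+2\geq 3 & 2q\\
\mathrm{FII} & F_4/Spin(9) & 2\\
\mathrm{EIV} & E_6/F_4 & 2\\
\mathrm{EIII} & E_6/Spin(10)U(1) & 3\\
\mathrm{EVII} & E_7/E_6U(1) & 3\\
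\mathrm{EIX} & E_8/E_7Sp(1) & 5
\end{array}
\end{equation}
In particular, the irreducible spaces on which hidden quadratic Killing
tensors are known are the only ones that have them. The first line shows
that no computation in bounded rank could have decided the general
question.

One step, the extension to the boundary, is suggested by the work of \v Cap and Gover \cite{CG} on
projectively compact metrics. They use prolongation to show that
solutions of a projectively invariant overdetermined equation extend to
the boundary at infinity. They then obtain information on the interior
from the boundary values and the geometry that the boundary inherits.
The Killing tensor equation is of this kind, and real hyperbolic space
is the model of their setting. For a general symmetric space of
non--compact type we have no extension of the projective structure at
our disposal, but Killing tensors still extend. The conformal
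boundary is replaced by the Furstenberg boundary, and the extension
comes from combining prolongation with the presence of flats.

This is done in Section \ref{2}. Proposition \ref{ext} provides the
extension, and Theorem \ref{recon} identifies the boundary data that
occur. In Section \ref{3} we retain only the part of these data that is
tangent to the boundary. Theorem \ref{structure} shows that this divides
out precisely the parallel tensors, and that every holomorphic symmetric
tensor field on the complexified boundary is obtained. The cotangent
bundle of that manifold resolves the closure of a nilpotent orbit. It
follows in Proposition \ref{crit} that hidden Killing tensors have just
two sources: non--normality of this closure, and invariants of the
isotropy representation that do not extend to the isometry algebra. Both
have been studied in representation theory, and in Section \ref{4} we
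use theorems of Helgason, Kostant, Kraft--Procesi and Broer to complete
the classification. There we also construct hidden Killing tensors
explicitly and find their least rank.

The algebra in Sections \ref{2} and \ref{3} has close precedents. Knop
\cite{Kn1,Kn2,Kn3} developed, for general actions of reductive groups, a
theory of the normalized image of the moment map, of the flows of
invariant Hamiltonians, and of logarithmic cotangent bundles of
compactifications. In view of Lemma \ref{flats}, Theorems \ref{recon}
and \ref{structure} should be regarded as a form of that theory for
symmetric spaces, for which we give direct proofs. Normality of
varieties like our moment image was studied by Richardson \cite{Ri} and
Broer \cite{Br2}, and Proposition \ref{koszul} uses the Kempf--Weyman
technique \cite{We}. The reduction to irreducible spaces and the use of
duality are due to Matveev and Nikolayevsky \cite{MN3,MN2}; we include
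short proofs. What is new here is the resulting description of all
Killing tensors, the classification, and the determination of the least
ranks.

\section{Extension to the boundary}\label{2}
We first use prolongation to reduce to irreducible spaces and to make
the problem algebraic. We then show that Killing tensors have boundary
values and explain how to pass back from the boundary to the interior.
Standard facts on symmetric spaces are used as in \cite{He1}. The algebra
of regular functions on a complex variety $Z$ is denoted by $\C[Z]$.

\subsection{Prolongation and products}\label{2.1}
For a connected Riemannian manifold $M$, let $\cK_d(M)$ be the space of
smooth functions $TM\to\C$ which are homogeneous polynomials of degree
$d$ on each tangent space and invariant under the geodesic flow. Put
$\cK(M)=\bigoplus_d\cK_d(M)$ and let $\cD(M)$ be the subalgebra generated
by $\cK_1(M)$. Allowing complex values does not affect the question of
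decomposability.

The Killing tensor equation is projectively invariant and of finite
type. Its solutions correspond to the parallel sections of a linear
connection on a tractor bundle, see \cite{BCEG,GL}. In particular,
$\cK_d(M)$ is finite dimensional. We also use that
$\cK(\R^k)=\cD(\R^k)$, see \cite{Ta,Th}, so Killing tensors on $\R^k$
have polynomial coefficients.

\begin{prop}\label{prod}
Let $M=M'\times M''$ be a product of simply connected symmetric spaces,
with $M'$ irreducible and non--flat. Then
$\cK(M)=\cK(M')\otimes\cK(M'')$ and $\cD(M)=\cD(M')\otimes\cD(M'')$.
\end{prop}
\begin{proof}
Take $F\in\cK_d(M)$ and geodesics $c'$, $c''$ in the factors. The
pullback of $F$ along $(s,t)\mapsto(c'(s),c''(t))$ is a Killing tensor on
$\R^2$, so $F(\dot c'(s),\dot c''(0))$ is a polynomial in $s$. It is also
a matrix coefficient for the action on $\cK_d(M)$ of the transvections
along $c'$. These are generated by a semisimple element of the
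semisimple isometry algebra of $M'$, so the function is a linear
combination of exponentials. Hence it is constant.

Thus $F$ is invariant under the geodesic flow of the first factor, and
therefore also under that of the second. Homogeneous components of a
polynomial integral are integrals, so we may expand $F(\,\cdot\,,v'')$
in a basis of $\bigoplus_{j\leq d}\cK_j(M')$. As functions of $v''$, the
coefficients are linear combinations of finitely many functions
$F(v'_i,\,\cdot\,)$, so they lie in $\cK(M'')$. This proves the first
claim. The second follows from its part of degree one.
\end{proof}

\subsection{Killing tensors along flats}\label{2.2}
Until Section \ref{4.4}, $M$ is simply connected, irreducible and
non--flat, and we write $\cK$ and $\cD$ for its algebras. Let
$\fg_0=\fk_0\oplus\fs_0$ be the Lie algebra of Killing fields, decomposed
by the involution $\theta$ at a base point $o$. Complexifications are
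denoted by dropping the subscript, and $\langle\ ,\ \rangle$ is the
Killing form. Let $G$ be the simply connected complex group with Lie
algebra $\fg$, and let $K$, $G_0$, $K_0$ be the connected subgroups
corresponding to $\fk$, $\fg_0$, $\fk_0$. Then $M=G_0/K_0$ and
$TM=G_0\times_{K_0}\fs_0$.

\begin{prop}\label{alg}
Restriction to $G_0\times\fs_0$ identifies $\cK$ with the algebra of all
$F\in\C[G\times\fs]$ such that, for $k\in K$ and $s\in\C$,
\begin{equation}\label{kill}
F(gk,v)=F(g,\Ad(k)v),\qquad F(g\exp(sv),v)=F(g,v).
\end{equation}
\end{prop}
\begin{proof}
On $G_0\times\fs_0$, and for $k\in K_0$ and $s\in\R$, the equations say
that $F$ is a function on $TM$ which is invariant under the geodesic
flow. Since the real forms are Zariski dense, it remains to see that
each $F\in\cK_d$ is the restriction of a regular function. The finite
dimensional representation $\cK_d^*$ of $G_0$ extends to an algebraic
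representation of $G$. Evaluation at $v\in\fs_0=T_oM$ defines a
polynomial map $\phi:\fs_0\to\cK_d^*$, and $F(g,v)=(g\phi(v))(F)$.
\end{proof}

In this picture $\cK_1\cong\fg$ consists of the functions
$\langle X,\Ad(g)v\rangle$, so $\cD$ consists of the polynomials in
$\Ad(g)v$. The parallel symmetric tensors form the subalgebra
$\cI=\C[\fs]^K$, and we write $\cI_+$ for its part of positive degree.

Let $V$ be a finite dimensional $G$--module and $\phi:\fs\to V$ a
$K$--equivariant homogeneous polynomial map of degree $d$. By
\eqref{kill}, the components of $g\phi(v)$ are Killing tensors if and
only if
\begin{equation}\label{cov}
v\cdot\phi(v)=0\quad\text{for all }v\in\fs.
\end{equation}
Evaluating at $g=1$ shows that every $G$--homomorphism $V^*\to\cK_d$
arises in this way.

By Proposition \ref{alg}, the graded algebra $\cK$ depends only on the
pair $(\fg,\fk)$, so it is the same for $M$ and its dual. From now on we
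assume that $M$ is of non--compact type. Choose a maximal abelian
subspace $\fa_0\subset\fs_0$. Let $A=\exp(\fa)$ be the corresponding
complex torus and $L$ its centralizer in $G$. This is a connected group
with Lie algebra $\fl=(\fl\cap\fk)\oplus\fa$. The group
$W=N_K(\fa)/Z_K(\fa)$ is the Weyl group of the restricted root system,
and restriction to $\fa$ gives Chevalley's isomorphism
$\cI\cong\C[\fa]^W$.

Let $\fa_\reg\subset\fa$ be the set on which no restricted root
vanishes. Any $\xi\in\fa_\reg$ has centralizer $\fl$ in $\fg$ and $\fa$
in $\fs$, and $\fs=[\fk,\xi]\oplus\fa$. Hence the map
\begin{equation}\label{polar}
K\times\fa_\reg\to\fs,\qquad (k,\xi)\mapsto\Ad(k)\xi
\end{equation}
is a submersion onto a dense Zariski open subset $\fs'\subset\fs$. In
particular, $F\in\cK$ is determined by its restriction to $G\times\fa$.

\begin{lemma}\label{flats}
For $F\in\cK$, $\xi\in\fa$ and $l\in L$ we have $F(gl,\xi)=F(g,\xi)$.
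\end{lemma}
\begin{proof}
For $l\in\exp(\fl\cap\fk)$ this follows from the first equation in
\eqref{kill}. For $a\in A$, write $F(ga,\xi)=\sum_\chi a^\chi
F_\chi(g,\xi)$ as a finite sum over characters of $A$, which we view as
elements of $\fa^*$. The second equation gives
$\chi(\xi)F_\chi(g,\xi)=0$. Since $F_\chi$ is polynomial in $\xi$, it
vanishes for $\chi\neq0$. These two kinds of elements generate $L$.
\end{proof}

\subsection{The extension}\label{2.3}
Choose simple restricted roots $\alpha_1,\dots,\alpha_r$ and let
$\fn=\bigoplus_{\alpha>0}\fg_\alpha$. Let $P=LN$ be the parabolic
subgroup with Lie algebra $\fp=\fl\oplus\fn$. The projective manifold
$B=G/P$ is the complexification of the Furstenberg boundary of $M$. For
$a\in A$, $\xi\in\fa$ and $\eta=\sum\eta_\alpha\in\fn$, put
$\rho_i=a^{-2\alpha_i}$ and
$$
v(a,\xi,\eta)=\xi+\Ad(a^{-1})\eta-\theta\Ad(a^{-1})\eta\in\fs.
$$
Then
\begin{equation}\label{mom}
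\Ad(a)v(a,\xi,\eta)=\xi+\eta-\textstyle\sum_{\alpha>0}
a^{-2\alpha}\,\theta\eta_\alpha,
\end{equation}
and each $a^{-2\alpha}$ is a non--constant monomial in
$\rho_1,\dots,\rho_r$.

To see the meaning of these quantities, write the points of $M$ in
horospherical coordinates as $\bar na\cdot o$, with $a\in\exp(\fa_0)$ and
$\bar n$ in the real group $\bar N_0$ opposite to $N$. Allowing the
$\rho_i$ to vanish gives a chart at infinity, compare \cite{Os}. Its
corner $\rho=0$ is the open cell $\bar N_0$ of the Furstenberg boundary.
By \eqref{mom}, $\xi$ and $\eta$ describe the components of the covector
dual to $v$ with respect to the fields $\rho_i\partial/\partial\rho_i$
and the left invariant fields on $\bar N_0$. For real hyperbolic space,
$\rho_1$ is a defining function for the boundary of the Klein model,
which is projectively compact of order two in the sense of \cite{CG}.

Along the boundary, these covectors form the real points of the vector
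bundle
$$
Y=G\times_P(\fa\oplus\fn)\to B.
$$
It comes with the maps $\mu:Y\to\fg$ and $\pi:Y\to\fa$ given by
$\mu[g,y]=\Ad(g)y$ and $\pi[g,\xi+\eta]=\xi$. We grade $\C[Y]$ by the
degree along the fibers over $B$.

\begin{prop}\label{ext}
For $F\in\cK$, the function $F(ga,v(a,\xi,\eta))$ is a polynomial in
$\rho_1,\dots,\rho_r$ whose coefficients are regular in $(g,\xi,\eta)$.
Its value at $\rho=0$ defines a function $\beta F\in\C[Y]$, and
\begin{equation}\label{beta}
\beta F[g,\xi]=F(g,\xi)\quad\text{for all }\xi\in\fa.
\end{equation}
The map $\beta:\cK\to\C[Y]$ is an injective $G$--equivariant homomorphism
of graded algebras. It maps $\cD$ onto $\mu^*\C[\fg]$ and $\cI$ onto
$\pi^*\C[\fa]^W$.
\end{prop}
\begin{proof}
By Proposition \ref{alg}, the function is a finite sum
$\sum_\chi a^\chi\Phi_\chi(g,\xi,\eta)$ with regular coefficients. Fix
$g\in G$ and $\xi_0\in\fa_\reg$. The map $G/L\times\fa\to\fg$ sending
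$(g'L,\xi)$ to $\Ad(g')\xi$ is an immersion at $(L,\xi_0)$. By Lemma
\ref{flats}, there is thus a holomorphic function $f$ on a neighborhood
of $\xi_0$ in $\fg$ such that
\begin{equation}\label{local}
f(\Ad(g')\xi)=F(gg',\xi)
\end{equation}
for $(g',\xi)$ close to $(1,\xi_0)$. Since \eqref{polar} is a submersion,
any $v\in\fs$ close to $\xi_0$ is of the form $\Ad(k)\xi$ with $(k,\xi)$
close to $(1,\xi_0)$. For $a$ close to $1$ we get
$F(ga,v)=F(gak,\xi)=f(\Ad(a)v)$. By \eqref{mom}, this gives
\begin{equation}\label{compare}
\textstyle\sum_\chi a^\chi\Phi_\chi(g,\xi,\eta)=
f\big(\xi+\eta-\sum_{\alpha>0}a^{-2\alpha}\,\theta\eta_\alpha\big)
\end{equation}
for $(a,\xi,\eta)$ close to $(1,\xi_0,0)$.

If $(\xi,\eta)$ is close enough to $(\xi_0,0)$, the right hand side is a
holomorphic function of $\rho$ on the whole polydisc $|\rho_i|<2$. The
preimage of this polydisc in $A$ is connected, since it is the product of
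the compact torus $\exp(i\fa_0)$ and the exponential of a convex subset
of $\fa_0$. So \eqref{compare} holds on all of it. Now compare Fourier
series on the compact torus. We see that $\Phi_\chi(g,\xi,\eta)=0$ unless
$a^\chi$ is a monomial in the $\rho_i$, and that
$\Phi_0(g,\xi,\eta)=f(\xi+\eta)$. The $\Phi_\chi$ are polynomial in
$(\xi,\eta)$ and $g$ was arbitrary, so the first claim follows.

View $\Phi_0$ as a function on $G\times(\fa\oplus\fn)$. By
\eqref{local}, we have $\Phi_0(g,\Ad(n)\xi)=F(gn,\xi)$ for
$(n,\xi)\in N\times\fa$ close to $(1,\xi_0)$. By regularity this holds
for all $(n,\xi)$, and by Lemma \ref{flats} we may replace $n$ by any
element of $P$. Since $\Ad(P)\fa$ is dense in $\fa\oplus\fn$, we obtain
$\Phi_0(gp,y)=\Phi_0(g,\Ad(p)y)$ for all $p\in P$. So $\Phi_0$ descends
to $Y$ and satisfies \eqref{beta}. Both $F$ and $\beta F$ are determined
by the values occurring in \eqref{beta}, which implies the remaining
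claims.
\end{proof}

\subsection{Reconstruction from the boundary}\label{2.4}
The map $(n,\xi)\mapsto\Ad(n)\xi$ is an isomorphism from
$N\times\fa_\reg$ to $\fa_\reg+\fn$. Hence $(gL,\xi)\mapsto[g,\xi]$
identifies $G/L\times\fa_\reg$ with $\pi^{-1}(\fa_\reg)\subset Y$. If
$k_w\in N_K(\fa)$ represents $w\in W$, then
$$
w\cdot(gL,\xi)=(gk_w^{-1}L,w\xi)
$$
defines an action of $W$ on this open set, and thus on the field $\C(Y)$
of rational functions. Geometrically, it permutes the Weyl chambers at
infinity of a flat. The action commutes with $G$ and with rescaling of
$\xi$. Moreover, $\mu$ is invariant and $\pi$ is equivariant.

Since $Y$ is a closed subvariety of $B\times\fg$, the map $\mu$ is
proper, so $\C[Y]$ is a finitely generated module over $\mu^*\C[\fg]$. As
$Y$ is smooth, $\C[Y]$ therefore is the integral closure of
$\mu^*\C[\fg]$ in $\C(Y)$. In particular, $W$ preserves $\C[Y]$.

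\begin{thm}\label{recon}
The map $\beta$ is an isomorphism from $\cK$ onto $\C[Y]^W$. In
particular, $\cK$ is a finitely generated $\cD$--module.
\end{thm}
\begin{proof}
By \eqref{kill} and \eqref{beta}, $\beta$ has values in $\C[Y]^W$.
Conversely, take $f\in\C[Y]^W$. If $\Ad(k)\xi=\Ad(k')\xi'$ with
$k,k'\in K$ and $\xi,\xi'\in\fa_\reg$, then $k^{-1}k'$ normalizes $\fa$,
since $\fa$ is the centralizer in $\fs$ of both $\xi$ and $\xi'$. So
$f[gk,\xi]=f[gk',\xi']$. Since \eqref{polar} is a submersion,
$$
F(g,\Ad(k)\xi):=f[gk,\xi]
$$
defines a regular function on $G\times\fs'$. It satisfies \eqref{kill},
because $[gk\exp(s\xi),\xi]=[gk,\xi]$.

Now $f$ satisfies a monic polynomial equation with coefficients in
$\mu^*\C[\fg]$. Hence $F$ satisfies a monic equation whose coefficients
are polynomials in $\Ad(g)v$. Since $\C[G\times\fs]$ is integrally
closed, $F$ is regular on $G\times\fs$. Thus $F\in\cK$, and $\beta F=f$
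by \eqref{beta}. The last claim holds since $\cD$ is Noetherian and
$\C[Y]$ is a finitely generated $\cD$--module.
\end{proof}

\section{Boundary geometry and the algebra of Killing tensors}\label{3}
The subbundle $\pi^{-1}(0)=G\times_P\fn$ of $Y$ is the cotangent bundle
$T^*B$. Restricting $\beta F$ to it, we obtain the \emph{boundary value}
$bF$ of a Killing tensor $F$. This defines a homomorphism
$$
b:\cK\to\cB:=\C[T^*B]=\textstyle\bigoplus_d\cB_d,\qquad
\cB_d=H^0(B,S^dTB).
$$
In this section we find its kernel and image, and draw the consequences
for generators of $\cK$.

\subsection{The nilpotent orbit of the boundary}\label{3.1}
Let $h\in\fa_0$ be defined by $\alpha_i(h)=2$ for all $i$, and choose
non--zero real elements $X_i\in\fg_{\alpha_i}$. The brackets
$[X_i,\theta X_i]$ form a basis of $\fa_0$, so
$h=\sum c_i[X_i,\theta X_i]$ for some numbers $c_i$. For $i\neq j$ we have
$[X_i,\theta X_j]=0$, since $\alpha_i-\alpha_j$ is not a root. Hence
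$e=\sum X_i$, $h$ and $\sum c_i\theta X_i$ form an
$\mathfrak{sl}_2$--triple. We put $O=\Ad(G)e$. The following facts are
well known.

\begin{lemma}\label{orbit}
The map $\mu$ sends $T^*B$ birationally onto $\barO$. Thus $\cB$ is the
normalization of $b(\cD)=\C[\barO]$, and $\cB^G=\C$. Moreover,
$H^i(B,S^dTB)=0$ for all $i>0$ and $d\geq0$.
\end{lemma}
\begin{proof}
The eigenvalues of $\operatorname{ad}(h)$ are even, its kernel is $\fl$,
and its positive eigenspaces add up to $\fn$. By $\mathfrak{sl}_2$--theory,
the stabilizer $G_e$ lies in $P$ and has dimension $\dim L$, see
\cite[Chapter 3]{CM}. So the $P$--orbit of any point of $O\cap\fn$ has
dimension at least $\dim\fn$. Hence $O\cap\fn$ is a single $P$--orbit,
which is open in $\fn$, and $\mu(T^*B)=\barO$ by properness. Any point of
$T^*B$ over $e$ can then be written as $[g,e]$ with $g\in G_e\subset P$,
so it equals $[1,e]$. This proves birationality, and the statements on
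$\cB$ follow.

The canonical bundle of the symplectic manifold $T^*B$ is trivial and
$\barO$ is affine. By the Grauert--Riemenschneider theorem \cite{GR}, the
structure sheaf of $T^*B$ has no higher cohomology. Decomposing by
degree gives the last claim.
\end{proof}

\subsection{The structure theorem}\label{3.2}
Let $d_1,\dots,d_r$ be the degrees of the basic invariants of $W$, so
$\cI$ is a polynomial algebra on generators of these degrees.

\begin{thm}\label{structure}
The boundary value map $b:\cK\to\cB$ is surjective with kernel
$\cI_+\cK$. If $\mathcal H\subset\cK$ is a graded $G$--submodule which is
mapped isomorphically onto $\cB$, then multiplication
$\cI\otimes\mathcal H\to\cK$ is an isomorphism. In particular,
\begin{equation}\label{hilb}
\sum_{d\geq0}\dim(\cK_d)\,z^d=\prod_{i=1}^r\frac1{1-z^{d_i}}\cdot
\sum_{d\geq0}\chi(B,S^dTB)\,z^d.
\end{equation}
\end{thm}
\begin{proof}
The part of degree $d$ of $\C[Y]$ is $H^0(B,S^dY^*)$. The bundle $Y^*$
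contains the trivial bundle with fiber $\fa^*$, and the quotient is $TB$.
So $S^dY^*$ has a filtration with quotients $S^j\fa^*\otimes S^{d-j}TB$.
By the vanishing in Lemma \ref{orbit}, the induced filtration of
$H^0(B,S^dY^*)$ has quotients $S^j\fa^*\otimes\cB_{d-j}$. Hence the
restriction $\C[Y]\to\cB$ is onto. Moreover, for any graded subspace
$\mathcal H\subset\C[Y]$ which restricts isomorphically to $\cB$,
multiplication gives
\begin{equation}\label{free}
\C[\fa]\otimes\mathcal H\cong\C[Y].
\end{equation}

In particular, the kernel of the restriction is generated by $\fa^*$, so
it is $W$--invariant. Thus $W$ acts on $\cB$ by algebra automorphisms.
These fix $\C[\barO]$ pointwise, and $\cB$ lies in the field of fractions
of $\C[\barO]$. So the action on $\cB$ is trivial, and averaging over $W$
shows that $\C[Y]^W\to\cB$ is onto. By Theorem \ref{recon} this means
that $b$ is onto.

Now take $\mathcal H\subset\cK\cong\C[Y]^W$ as in the statement. Passing
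to $W$--invariants in \eqref{free} gives
$\C[\fa]^W\otimes\mathcal H\cong\cK$. This also determines the kernel of
$b$. Finally, $\dim\cB_d=\chi(B,S^dTB)$ by Lemma \ref{orbit}.
\end{proof}

The Euler characteristics in \eqref{hilb} can be computed by
Riemann--Roch or by Bott's theorem. If $P$ is a Borel subgroup, then
$\cB$ is the ring of functions on the nilpotent cone, whose Hilbert
series is known from \cite{Ko}. For instance, for a simply connected
compact simple Lie group of dimension $m$, the series \eqref{hilb} equals
$(1-z)^{-2m}\prod_i(1-z^{d_i})$.

\subsection{Generators}\label{3.3}
We can now say where hidden Killing tensors come from.

\begin{prop}\label{crit}
(i) An element of $\cI$ is decomposable if and only if it is the
restriction of an element of $\C[\fg]^G$.

(ii) We have $\cK=\cD$ if and only if $\cI\subset\cD$ and $\barO$ is
normal.

(iii) If $\cI_j\subset\cD$ and $\cB_j=\fg\cdot\cB_{j-1}$ for
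$1\leq j\leq d$, then $\cK_j=\cD_j$ for $j\leq d$.
\end{prop}
\begin{proof}
Part (i) holds since the surjection $\C[\fg]\to\cD$ remains surjective on
$G$--invariants. In (iii), Theorem \ref{structure} gives
$\cK_j=\fg\cdot\cK_{j-1}+\sum_{i=1}^j\cI_i\cK_{j-i}$, and the claim
follows by induction. By Lemma \ref{orbit}, $\barO$ is normal if and only
if $\cB$ is generated by $\fg$. So one implication in (ii) follows from
(iii), and the other from surjectivity of $b$.
\end{proof}

The second assumption in (iii) can be tested cohomologically. Choose a
Cartan subalgebra of $\fl$, and order the roots of $\fg$ in such a way
that $\fp$ contains all \emph{negative} root spaces. We number the simple
roots $\gamma_j$ of $\fg$ as in Bourbaki and write weights as
$\lambda=\sum c_j(\lambda)\gamma_j$. The simple roots of $\fl$ are the
black nodes of the Satake diagram of $\fg_0$, and the others are the
white nodes. The only positive roots of $\fg$ that occur in $\fp$ are
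those of $\fl$.

\begin{prop}\label{koszul}
Let $d\geq1$ and put $\underline{\fp}=G\times_P\fp$.

(i) As $G$--modules,
$\cB_d/\fg\cdot\cB_{d-1}\cong H^d(B,\Lambda^d\underline{\fp})$. In
particular, $\cK$ is generated by $\cI$ and the Killing tensors of rank
at most $\dim B=\dim M-r$.

(ii) Let $\fg$ be simple with highest short root $\sigma$, and let $\nu$
be the highest weight of an irreducible summand of
$\cB_d/\fg\cdot\cB_{d-1}$. Then $c_j(\nu)\geq c_j(\sigma)$ for all $j$.
Moreover, there is a weight $\lambda$ of $\Lambda^d\fp$ such that
$$
J=\{j:c_j(\nu)>c_j(\lambda)\}
$$
has at most $d$ elements. This set contains all white nodes.
\end{prop}
\begin{proof}
(i) The exact sequence $0\to\underline{\fp}\to\fg\to TB\to0$, in which
$\fg$ stands for the trivial bundle, gives the exact Koszul complex
$$
0\to\Lambda^d\underline{\fp}\to\Lambda^d\fg\to\Lambda^{d-1}\fg\otimes TB
\to\dots\to\fg\otimes S^{d-1}TB\to S^dTB\to0.
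$$
By Lemma \ref{orbit} this is an acyclic resolution of
$\Lambda^d\underline{\fp}$, which gives the isomorphism. The cohomology
vanishes for $d>\dim B$, so the second statement follows from Theorem
\ref{structure}.

(ii) The weight $\nu$ lies in the root lattice, and it is non--zero since
$\cB^G=\C$. Among the non--zero dominant elements of the root lattice,
$\sigma$ is the smallest, which is the first claim.

Filter $\Lambda^d\fp$ by $P$--submodules with irreducible quotients. Our
summand occurs in $H^d$ of the bundle induced by one of the quotients.
Let $\lambda$ be the highest weight of that quotient, and let $\delta$ be
half the sum of the positive roots. By Bott's theorem \cite{Bott},
$\lambda+\delta=w(\nu+\delta)$ for an element $w$ of length $d$ in the
Weyl group of $\fg$. Hence $\nu-\lambda$ is a combination of the at most
$d$ simple roots that occur in a reduced expression for $w$. Finally, for
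a white node we have $c_j(\lambda)\leq0<c_j(\sigma)$.
\end{proof}

\section{Hidden symmetries}\label{4}
It remains to apply these results to Cartan's list. For the Satake
diagrams and restricted root systems we refer to \cite[Chapter X]{He1}.
We first treat the spaces that do not occur in \eqref{table}. For the
others we exhibit hidden Killing tensors and use Proposition
\ref{koszul} to exclude smaller ranks.

\subsection{Spaces without hidden Killing tensors}\label{4.1}
We need the following published results.
\begin{itemize}
\item[(H)] The restriction $\C[\fg]^G\to\C[\fa]^W$ is surjective unless
$M$ is of type EIII, EIV, EVII or EIX, see \cite{He2}.
\item[(N1)] The nilpotent cone of a semisimple Lie algebra is normal
\cite{Ko}, and so is the closure of every nilpotent orbit in
$\mathfrak{sl}_n$ \cite{KP1}.
\item[(N2)] If $\fg$ is simple and the simple roots of $\fl$ are short
and pairwise orthogonal, then $\Ad(G)\fn$ is normal, see \cite{Br1} and
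also \cite{JS}. In the simply laced case all roots count as short.
\item[(N3)] The closure of a nilpotent conjugacy class of $O(n,\C)$ or
$Sp(2n,\C)$ with Jordan type $\tau$ is normal unless it has a minimal
degeneration $\tau'<\tau$ with the following property: deleting common
first rows and columns of the two Young diagrams leaves a pair
$(2m-1,2m-1,1,1)<(2m,2m)$. See \cite{KP2}.
\end{itemize}

\begin{prop}\label{none}
If the compact dual of $M$ does not occur in \eqref{table}, then
$\cK=\cD$.
\end{prop}
\begin{proof}
By (H) and Proposition \ref{crit}, we have to show that
$\barO=\Ad(G)\fn$ is normal. If the Satake diagram has no black nodes,
then $\barO$ is the nilpotent cone. This includes the duals of the
compact simple groups. These cases and those with $\fg=\mathfrak{sl}_n$
are covered by (N1). For $\fg_0=\mathfrak{so}^*(2n)$, for
$\fg_0=\mathfrak{sp}(q,q)$ and for type EVI, the black nodes are short
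and pairwise non--adjacent, so (N2) applies. This leaves
$\mathfrak{so}(p,q)$ with $p\geq q+3$ and $\mathfrak{sp}(q+1,q)$.

For $\mathfrak{so}(p,q)$ with $p>q$, the weights of $\fa$ on the defining
representation are $\pm x_1,\dots,\pm x_q$ with multiplicity one and $0$
with multiplicity $p-q$. The simple restricted roots are $x_i-x_{i+1}$
and $x_q$, so $x_i(h)=2(q+1-i)$. For $\mathfrak{sp}(p,q)$ with $p>q$ the
same holds with all multiplicities doubled. So the Jordan type of $e$ is
\begin{equation}\label{jordan}
\tau=(2q+1,1^{p-q-1})\quad\text{or}\quad
\tau=(2q+1,2q+1,1^{2(p-q-1)}),
\end{equation}
respectively.

In the orthogonal case $\tau$ has odd parts, so $O$ is a conjugacy class
of the full orthogonal group. The diagram of $\tau$ is a hook, and
deleting rows and columns from a hook cannot produce $(2m,2m)$. In the
symplectic case with $p=q+1$ we have $\tau=(2q+1,2q+1)$. To reach
$(2m,2m)$ one would have to delete the first column. But any $\tau'<\tau$
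has at least three rows, so this column is not common to both diagrams.
In both cases $\barO$ is normal by (N3).
\end{proof}

\subsection{Quaternionic Grassmannians}\label{4.2}
Let $\fg_0=\mathfrak{sp}(p,q)$ with $p\geq q+2\geq3$, and put $n=p+q$.
Then $G=Sp(U)$ for a complex symplectic space $U$ of dimension $2n$, and
$K=Sp(E)\times Sp(E^\perp)$ for a non--degenerate subspace $E$ of
dimension $2q$. The elements of $\fs$ are those $v\in\fg$ which map $E$
to $E^\perp$ and $E^\perp$ to $E$. Fix a basis $u_1,\dots,u_{2q}$ of $E$
and define $\phi:\fs\to\Lambda^{4q}U$ by
\begin{equation}\label{phi}
\phi(v)=u_1\wedge\dots\wedge u_{2q}\wedge vu_1\wedge\dots\wedge vu_{2q}.
\end{equation}

\begin{prop}\label{quat}
The components of $g\phi(v)$ are Killing tensors of rank $2q$, and not
all of them are decomposable. Every Killing tensor of rank less than
$2q$ is decomposable.
\end{prop}
\begin{proof}
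Since $Sp(E)\subset SL(E)$, the map $\phi$ is $K$--equivariant. Each term
in $v\cdot\phi(v)$ either has a repeated factor $vu_i$ or has $2q+1$
factors from $E$. So \eqref{cov} holds.

Suppose that $g\phi(v)=\Phi(\Ad(g)v)$ for a polynomial map
$\Phi:\fg\to\Lambda^{4q}U$. Then $\Phi$ is $G$--equivariant on the closure
of $\Ad(G)\fs$. This closure contains $\mu(Y)$, in which $\Ad(G)\fa$ is
dense, and hence it contains $\barO$. Using the symplectic form, view
$x\in\fg$ as a symmetric map $U^*\to U$, so that
$\Lambda^{4q}x\in\Lambda^{4q}U\otimes\Lambda^{4q}U$. For $v\in\fs$, the
corresponding symmetric tensor is
$\sum c^{ij}(u_i\otimes vu_j+vu_j\otimes u_i)$ for a fixed invertible
matrix $(c^{ij})$. Hence $\Lambda^{4q}v=c\,\phi(v)\otimes\phi(v)$ for a
constant $c\neq0$. By equivariance and continuity,
\begin{equation}\label{square}
\Lambda^{4q}x=c\,\Phi(x)\otimes\Phi(x)\quad\text{for all }x\in\barO.
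\end{equation}

The symplectic partition $(2q,2q,2,2,1^{2(p-q-2)})$ is dominated by the
second partition in \eqref{jordan}. So $\barO$ contains an element $x$ of
this Jordan type, see \cite[Chapter 6]{CM}. It has rank $4q$, and by
\eqref{square}, $\Phi(x)$ spans the line
$\Lambda^{4q}(\operatorname{im}x)$. By the normal form for nilpotent
elements of $\mathfrak{sp}(U)$, there is a non--degenerate
$x$--invariant plane $U'\subset U$ on which $x$ is a Jordan block of size
two. Let $s\in G$ act by $-1$ on $U'$ and by $1$ on its orthogonal
complement. Then $s$ commutes with $x$, so $s\Phi(x)=\Phi(x)$. But $s$
acts on $\operatorname{im}x$ with determinant $-1$, which is a
contradiction.

For the last claim, by (H) and Proposition \ref{crit} it suffices to show
that $\cB_d=\fg\cdot\cB_{d-1}$ for $1\leq d<2q$. Suppose not, and take
$\nu$, $\lambda$ and $J$ as in Proposition \ref{koszul}. The white nodes
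are $2,4,\dots,2q$. The nodes $j=1,3,\dots,2q-1$ are isolated black
nodes, so $c_j(\lambda)\leq1$ for these. Since $c_j(\sigma)=2$ for
$2\leq j\leq n-1$, we get $\{2,3,\dots,2q\}\subset J$. This forces
$d=2q-1$ and $1\notin J$, whence $c_1(\nu)=1$. In standard coordinates
$c_1(\nu)$ is the first entry of $\nu$. So $\nu=(1,\dots,1,0,\dots,0)$,
and the corresponding self--dual module is contained in the exterior
algebra $\Lambda U$.

Since $\cB_d$ is a quotient of $\cK_d$, we obtain a non--zero
$K$--equivariant map $\psi:\fs\to\Lambda U$, homogeneous of odd degree,
which satisfies \eqref{cov}. By Lemma \ref{flats}, $\psi(\xi)$ is
$L$--invariant for $\xi\in\fa$. Decompose $U$ into weight spaces for
$\fa$ as
$$
U=U_0\oplus\textstyle\bigoplus_{i=1}^q(U_{x_i}\oplus U_{-x_i}).
$$
Then $L=Sp(U_0)\times\prod_iGL(U_{x_i})$. By classical invariant theory,
$(\Lambda U)^L$ is generated by the symplectic bivectors of these $q+1$
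summands. An element $k\in N_K(\fa)$ representing $-1\in W$ preserves
each summand and hence fixes each bivector. Thus
$\psi(-\xi)=k\psi(\xi)=\psi(\xi)$. Since $\psi$ is odd, it vanishes on
$\fa$ and hence on $\fs$, which is a contradiction.
\end{proof}

\subsection{The exceptional spaces}\label{4.3}
For the four exceptions in (H), we obtain hidden Killing tensors of least
rank by differentiating a parallel tensor along the fibers. For EIV this
recovers the existence result of \cite{EL}.

\begin{prop}\label{exc}
For $M$ of type EIV, EIII, EVII and EIX, the least rank of a hidden
Killing tensor is $2$, $3$, $3$ and $5$, respectively.
\end{prop}
\begin{proof}
The restricted root systems are $A_2$, $BC_2$, $C_3$ and $F_4$. So the
second basic invariant $Q\in\cI$ has degree $m=3$, $4$, $4$ and $6$,
respectively. The second basic invariant of $\fg$ has degree $5$, $5$,
$6$ and $8$. Hence the elements of $\C[\fg]^G$ of degree at most $m$ are
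polynomials in the Killing form, and $Q\notin\cD$ by Proposition
\ref{crit}.

Let $\phi:\fs\to\fs\subset\fg$ be the gradient of $Q$. Invariance of $Q$
gives $\langle X,[v,\phi(v)]\rangle=\langle[X,v],\phi(v)\rangle=0$ for
all $X\in\fk$. So $[v,\phi(v)]=0$, and the components of $\Ad(g)\phi(v)$
are Killing tensors of rank $m-1$. They are not all decomposable, because
$$
mQ(v)=\langle\Ad(g)\phi(v),\Ad(g)v\rangle.
$$

The elements of $\cI$ of degree less than $m$ are polynomials in the
metric, so they are decomposable. By Proposition \ref{crit}, it remains
to show that $\cB_d=\fg\cdot\cB_{d-1}$ for $1\leq d\leq m-2$. For EIV
there are two white nodes, and for EIII and EVII there are three. In
these cases the claim follows from part (ii) of Proposition
\ref{koszul}.

For EIX, suppose that the claim fails for some $d\leq4$, and take $\nu$,
$\lambda$ and $J$ as in that proposition. The white nodes are $1$, $6$,
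$7$ and $8$. The black nodes form a diagram of type $D_4$ with $\gamma_5$
as an end node. So every weight of $\fp$ has $c_5\leq1$, and
$c_5(\lambda)\leq4$. But $c_5(\nu)\geq c_5(\sigma)=5$. Hence $J$ has at
least five elements, which is a contradiction.
\end{proof}

\subsection{The classification}\label{4.4}
We now drop the assumptions that $M$ is irreducible and of non--compact
type.

\begin{thm}\label{main}
Let $M$ be a simply connected Riemannian symmetric space.

(i) All Killing tensors on $M$ are polynomials in Killing vector fields
if and only if no irreducible factor of $M$ is, up to scale and duality,
one of the spaces in \eqref{table}.

(ii) If there are such factors, then the least rank of a hidden Killing
tensor on $M$ is the smallest of the numbers listed for them in
\eqref{table}.

In particular, $M$ has a hidden Killing tensor of rank two if and only
if, up to scale and duality, it has a factor $\mathbb HP^n$ with
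$n\geq3$, $F_4/Spin(9)$ or $E_6/F_4$.
\end{thm}
\begin{proof}
By Proposition \ref{prod}, $\cK(M)$ and $\cD(M)$ are the graded tensor
products of the corresponding algebras of the de Rham factors. The two
algebras agree for the Euclidean factor. So it suffices to treat an
irreducible non--flat space, which by Proposition \ref{alg} we may take
to be of non--compact type. The spaces not in \eqref{table} are covered
by Proposition \ref{none}. The Cayley plane has hidden Killing tensors of
rank two by \cite{MN1}, and tensors of rank at most one are decomposable
by definition. The other lines of \eqref{table} are Propositions
\ref{quat} and \ref{exc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMMT} A. Bolsinov, V.S. Matveev, E. Miranda, S. Tabachnikov,
\emph{Open problems, questions and challenges in finite-dimensional
integrable systems}, Philos. Trans. Roy. Soc. A \textbf{376} (2018),
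20170430.

\bibitem{Bott} R. Bott, \emph{Homogeneous vector bundles}, Ann. of Math.
\textbf{66} (1957), 203--248.

\bibitem{BCEG} T. Branson, A. \v Cap, M. Eastwood, A.R. Gover,
\emph{Prolongations of geometric overdetermined systems}, Internat. J.
Math. \textbf{17} (2006), 641--664.

\bibitem{Br1} A. Broer, \emph{Normality of some nilpotent varieties and
cohomology of line bundles on the cotangent bundle of the flag variety},
in: Lie theory and geometry, Progr. Math. \textbf{123}, Birkh\"auser,
1994, 1--19.

\bibitem{Br2} A. Broer, \emph{Decomposition varieties in semisimple Lie
algebras}, Canad. J. Math. \textbf{50} (1998), 929--971.

\bibitem{CG} A. \v Cap, A.R. Gover, \emph{Projective compactness and
conformal boundaries}, Math. Ann. \textbf{366} (2016), 1587--1620.

\bibitem{CM} D.H. Collingwood, W.M. McGovern, \emph{Nilpotent orbits in
semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

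\bibitem{DN} O. Dearricott, Y. Nikolayevsky, \emph{Killing tensors on
projective spaces}, arXiv:2607.05819.

\bibitem{E} M. Eastwood, \emph{Killing tensors on complex projective
space}, arXiv:2309.00589.

\bibitem{EL} M. Eastwood, T. Leistner, \emph{Prolongation and Killing
two-tensors}, arXiv:2604.17855.

\bibitem{GL} A.R. Gover, T. Leistner, \emph{Invariant prolongation of the
Killing tensor equation}, Ann. Mat. Pura Appl. \textbf{198} (2019),
307--334.

\bibitem{GR} H. Grauert, O. Riemenschneider, \emph{Verschwindungss\"atze
f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen}, Invent.
Math. \textbf{11} (1970), 263--292.

\bibitem{He1} S. Helgason, \emph{Differential geometry, Lie groups, and
symmetric spaces}, Academic Press, 1978.

\bibitem{He2} S. Helgason, \emph{Some results on invariant differential
operators on symmetric spaces}, Amer. J. Math. \textbf{114} (1992),
789--811.

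\bibitem{JS} B. Johnson, E. Sommers, \emph{Equations for some nilpotent
varieties}, Int. Math. Res. Not. (2020).

\bibitem{Kn1} F. Knop, \emph{Weylgruppe und Momentabbildung}, Invent.
Math. \textbf{99} (1990), 1--23.

\bibitem{Kn2} F. Knop, \emph{The asymptotic behavior of invariant
collective motion}, Invent. Math. \textbf{116} (1994), 309--328.

\bibitem{Kn3} F. Knop, \emph{A Harish-Chandra homomorphism for reductive
group actions}, Ann. of Math. \textbf{140} (1994), 253--288.

\bibitem{Ko} B. Kostant, \emph{Lie group representations on polynomial
rings}, Amer. J. Math. \textbf{85} (1963), 327--404.

\bibitem{KP1} H. Kraft, C. Procesi, \emph{Closures of conjugacy classes of
matrices are normal}, Invent. Math. \textbf{53} (1979), 227--247.

\bibitem{KP2} H. Kraft, C. Procesi, \emph{On the geometry of conjugacy
classes in classical groups}, Comment. Math. Helv. \textbf{57} (1982),
539--602.

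\bibitem{MNN} V.S. Matveev, A.K. Nguyen, Y. Nikolayevsky, \emph{Quadratic
Killing tensors on classical Lie groups are decomposable},
arXiv:2607.04208.

\bibitem{MN1} V.S. Matveev, Y. Nikolayevsky, \emph{Quadratic Killing
tensors on symmetric spaces which are not generated by Killing vector
fields}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), 1043--1049.

\bibitem{MN3} V.S. Matveev, Y. Nikolayevsky, \emph{Killing tensors on
reducible spaces}, Manuscripta Math.

\bibitem{MN2} V.S. Matveev, Y. Nikolayevsky, \emph{On Killing tensors on
Riemannian symmetric spaces}, arXiv:2604.27950.

\bibitem{NN} A.K. Nguyen, Y. Nikolayevsky, \emph{Quadratic Killing tensors
on some symmetric spaces of higher rank}, arXiv:2607.25075.

\bibitem{Os} T. Oshima, \emph{A realization of Riemannian symmetric
spaces}, J. Math. Soc. Japan \textbf{30} (1978), 117--132.

\bibitem{Ri} R.W. Richardson, \emph{Normality of $G$-stable subvarieties
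of a semisimple Lie algebra}, in: Algebraic groups, Utrecht 1986, Lecture
Notes in Math. \textbf{1271}, Springer, 1987, 243--264.

\bibitem{Ta} M. Takeuchi, \emph{Killing tensor fields on spaces of
constant curvature}, Tsukuba J. Math. \textbf{7} (1983), 233--255.

\bibitem{Th} G. Thompson, \emph{Killing tensors in spaces of constant
curvature}, J. Math. Phys. \textbf{27} (1986), 2693--2699.

\bibitem{We} J. Weyman, \emph{Cohomology of vector bundles and syzygies},
Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
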